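\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\kL}{\mathcal L}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\rd}{{\rm d}}
\newcommand{\re}{\mathop{\rm Re}\nolimits}
\newcommand{\PV}{\mathop{\rm PV}\nolimits}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The growth of the Calder\'on commutators]{The sharp growth of the Calder\'on commutators via frozen coefficients}
\author{Claude}
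\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $L_2$-norm of the $n$th Calder\'on commutator is bounded independently of $n$ if its coefficients are real, and that its maximal size is of order $\sqrt n$ if they are complex.
For the Christ--Journ\'e commutators in $\R^d$ we determine the growth up to a logarithm.
The proof freezes the coefficients on all scales at once and controls the errors by one convex function.
\end{abstract}

\maketitle

\section{Introduction}\label{Sec:1}

The Calder\'on commutators are the Taylor coefficients of the Cauchy integral on a Lipschitz graph, viewed as a function of the graph.
Given Lipschitz continuous functions $b_1,\ldots,b_n:\R\to\C$ and $\alpha\in L_2(\R)$, they are defined by
\begin{equation}\label{Bn}
B_{n,0}[b_1,\ldots,b_n,\alpha](x):=\frac1\pi\PV\int_\R\prod_{i=1}^n\frac{b_i(x)-b_i(y)}{x-y}\,\frac{\alpha(y)}{x-y}\,\rd y .
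\end{equation}
They belong to the family of singular integral operators $B_{n,m}$ through which the method of potentials expresses the Muskat and Mullins--Sekerka problems \cite{Ma18,EMM}.

The boundedness of \eqref{Bn} was established in \cite{Ca65} for $n=1$ and in \cite{CM78} for general $n$.
Since then the question has been how fast the best constant $c_n$ in
\begin{equation}\label{cn}
\|B_{n,0}[b_1,\ldots,b_n,\cdot]\|_{\kL(L_2(\R))}\leq c_n\prod_{i=1}^n\|b_i'\|_\infty
\end{equation}
grows.
An exponential bound \cite{Ca77} controls the Cauchy integral on graphs with small slope.
The bound $C(1+n)^4$ of Coifman, McIntosh, and Meyer \cite{CMM82} removed this restriction, and Christ and Journ\'e \cite{CJ87} lowered it to $C_\e(1+n)^{1+\e}$ for each $\e>0$.
Another proof of polynomial growth is given in \cite{Mus14}.
The best estimate known to us is linear in $n$ and concerns equal real coefficients.
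It is due to Mateu and Verdera, see \cite{Ve21}, and is proved in \cite{HMP26}, where the order $\sqrt n$ is also reached under additional regularity assumptions.
For the Cauchy integral itself, the optimal dependence on the Lipschitz constant was found by Murai and David \cite{Mu88,Da87}.

In this paper we determine the order of $c_n$.
It turns out that only the coefficients which are not real contribute to the growth.
Our first main result reads as follows.

\begin{thm}\label{MT1}
Given integers $n\geq1$ and $0\leq k\leq n$, let $c_{n,k}$ be the smallest constant such that \eqref{cn} holds whenever $b_{k+1},\ldots,b_n$ are real-valued.
There is an absolute constant $C$ such that
\[
C^{-1}\sqrt{1+k}\leq c_{n,k}\leq C\sqrt{1+k}.
\]
The lower bound already holds for $b_1=\ldots=b_k$ and $b_{k+1}=\ldots=b_n={\rm id}_\R$.
\end{thm}

In particular, for real coefficients \eqref{cn} holds with a constant that is independent of $n$.

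The counterparts of \eqref{Bn} in $\R^d$ were introduced in \cite{CJ87}.
Let $\delta\in(0,1]$ and let $K:\R^d\setminus\{0\}\to\C$ be a Borel function such that $\kappa_\omega(t):=t^dK(t\omega)$ satisfies
\begin{equation}\label{K}
|\kappa_\omega(t)|\leq1,\qquad |\kappa_\omega(t+h)-\kappa_\omega(t)|\leq (h/t)^\delta,\qquad \Big|\int_{\e<|z|<\varrho}K(z)\,\rd z\Big|\leq1
\end{equation}
for all $|\omega|=1$, $0<h\leq t$, and $0<\e<\varrho$.
Up to a constant factor, this class contains the H\"older continuous Calder\'on--Zygmund convolution kernels, and also the homogeneous kernels which are merely bounded and have mean zero on the sphere.
For bounded Borel functions $a_1,\ldots,a_n$ we set
\[
T_{\e,\varrho}[\alpha](x):=\int_{\e<|z|<\varrho}K(z)\prod_{i=1}^nM_za_i(x)\,\alpha(x+z)\,\rd z,\qquad M_z\phi(x):=\int_0^1\phi(x+sz)\,\rd s.
\]
For regular kernels, the norm of these operators was bounded by $C_\e(1+n)^{2+\e}$ in \cite{CJ87}, and by $Cn^2\ln^3(2+n)$ by Seeger, Smart, and Street \cite{SSS19}.
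The latter work also treats coefficients in $L_p$, which we do not consider.

\begin{thm}\label{MT2}
Let $d\geq1$ and $\delta\in(0,1]$. There is a constant $C=C(d,\delta)$ with the following properties.
Assume that $K$ satisfies \eqref{K}, that $|a_i|\leq 1$ for $1\leq i\leq n$, and that $a_{k+1},\ldots,a_n$ are real-valued. Then, for all $0<\e<\varrho$,
\begin{itemize}
\item[(i)] $\|T_{\e,\varrho}\|_{\kL(L_2(\R^d))}\leq C(1+k)\ln(2+n)$;
\item[(ii)] $\|T_{\e,\varrho}\|_{\kL(L_2(\R^d))}\leq C\sqrt{1+k}$ if $K$ is odd.
\end{itemize}
Moreover, for all $n$ and $k$ there exist such $K$, $a_i$, $\e$, $\varrho$ with $\|T_{\e,\varrho}\|_{\kL(L_2(\R^d))}\geq C^{-1}(1+k)$.
\end{thm}

We do not know to what extent the logarithm in (i) is necessary.

Our method resembles the localization argument of Escher, Matioc, and Matioc \cite{EMM}.
There the layer potentials are written in terms of the operators $B_{n,m}$, and these are replaced on small intervals by constant multiples of the Hilbert transform, the slope being frozen at a point.
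This requires a continuous slope.
For bounded slopes we freeze instead on each segment $[x,y]$ separately, replacing the coefficients and both densities by their means over the segment.
In Section~\ref{Sec:2} we dominate the oscillation of $u_1\cdots u_n$ by the Taylor remainder of the convex function $\exp((|u|^2-n)/2)$.
This function is bounded by $1$ on the relevant set, and its remainders telescope over the scales.
In Section~\ref{Sec:3.1} we deduce that freezing costs at most $C\sqrt{1+k}$.
The frozen form vanishes for odd kernels, and for general kernels it is estimated in Section~\ref{Sec:3.2}.
The main results are proved in Section~\ref{Sec:3.3}, the examples being constructed in Appendix~\ref{App}.

Two ideas are borrowed.
The function \eqref{Phi} below is a variant of the Bellman function for the Carleson embedding theorem, see \cite{NTV01}.
Repeating one profile on widely separated scales is a familiar way to obtain lower bounds, see \cite{Da87} and the recent counterexample \cite{CS26} to Kenig's conjecture.

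\subsection{Notation}
We identify $\C$ with $\R^2$ and write $|u|$ and $u\cdot v$ for the Euclidean norm and the real scalar product.
Derivatives are real derivatives, and
\[
R_\Psi(u,v):=\Psi(u)-\Psi(v)-\p\Psi(v)[u-v]
\]
is the first order Taylor remainder of a function $\Psi$.
For a function $\phi$ on $\R$ we denote by $\phi_I$ its mean over an interval $I$, and we set $\phi_t(x):=\phi_{[x,x+t]}$ and $\tau_t\phi:=\phi(\cdot+t)$.
The map $\phi\mapsto\phi_t$ is the Fourier multiplier with symbol $\mu(t\xi)$, where $\mu(s):=(e^{is}-1)/(is)$ satisfies
\begin{equation}\label{mu}
|\mu(s)|\leq\min\{1,2/|s|\},\qquad |1-\mu(s)|=|e^{is}-\mu(s)|\leq2\min\{1,|s|\}.
\end{equation}
The Fourier transform is normalized to be unitary.
Unless stated otherwise, constants $C$ depend at most on $d$ and $\delta$.

\section{Some convexity estimates}\label{Sec:2}

\subsection{Admissible functions}
Let $\cC$ be a compact convex subset of a Euclidean space and let $\Lambda\geq1$.
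Let $F:\cC\to\C$ be continuous and let $\Psi$ be real-valued and of class ${\rm C}^1$ near $\cC$.
We call $(F,\Psi)$ \emph{$\Lambda$-admissible} if
\begin{equation}\label{adm}
|F(u)|\leq1,\qquad 0\leq\Psi(u)\leq1,\qquad |F(u)-F(v)|^2\leq\Lambda^2R_\Psi(u,v)\qquad\text{for $u,\,v\in\cC$}.
\end{equation}
Then $R_\Psi\geq0$, so that $\Psi$ is convex on $\cC$.
The example behind our main results is
\begin{equation}\label{ex}
\cC:=\{z\in\C:|z|\leq1\}^k\times[-1,1]^{n-k},\qquad F(u):=\prod_{i=1}^nu_i,\qquad \Psi(u):=e^{(|u|^2-n)/2}.
\end{equation}

\begin{lemma}\label{L:1}
The pair \eqref{ex} is $\Lambda$-admissible with $\Lambda=C\sqrt{1+k}$. Moreover,
\begin{equation}\label{second}
|\p F(u)[w]|^2+|\p^2F(u)[w,w]|\leq C(1+k)\,\p^2\Psi(u)[w,w]
\end{equation}
for $u\in\cC$ and $w\in\C^k\times\R^{n-k}$.
\end{lemma}
\begin{proof}
We write $F=\Psi\Theta$, where $\Theta(u):=\prod_i\vartheta(u_i)$ and $\vartheta(z):=ze^{(1-|z|^2)/2}$.
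On the unit disc we have $|\vartheta|\leq1$, and the first two derivatives of $\vartheta$ are bounded.
We claim that on $\cC$
\begin{equation}\label{Theta}
|\Theta|\leq1,\qquad |\p\Theta[w]|\leq C\sqrt{1+k}\,|w|,\qquad |\p^2\Theta[w,w]|\leq C(1+k)|w|^2.
\end{equation}
For the product of the first $k$ factors this follows from $\sum_{i\leq k}|w_i|\leq\sqrt k\,|w|$.
To treat the real factors, let $s\in[-1,1]$ and $\sigma:=1-s^2$. Then
\[
1-\vartheta(s)^2=\int_0^\sigma re^r\,\rd r\geq\frac{\sigma^2}2,\qquad\text{hence}\qquad \vartheta'(s)^2=\sigma^2e^\sigma\leq2e(1-\vartheta(s)^2).
\]
Set $p_i:=1-\vartheta(u_i)^2\in[0,1]$ for $i>k$. Expanding $1=\prod_{i>k}(p_i+(1-p_i))$ gives
\[
\sum_ip_i\prod_{l\neq i}(1-p_l)\leq1,\qquad \sum_{i\neq j}p_ip_j\prod_{l\neq i,j}(1-p_l)\leq2,
\]
all indices being larger than $k$.
By the Cauchy--Schwarz inequality, the first derivative of $\prod_{i>k}\vartheta(u_i)$ in the direction $w$ is therefore bounded by $\sqrt{2e}\,|w|$, and the mixed terms of its second derivative by $2\sqrt2e|w|^2$.
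The diagonal terms are bounded by $C|w|^2$.
The product rule now yields \eqref{Theta}.

Given $u,v\in\cC$, let $s:=(|u|^2-|v|^2)/2$. Since $e^s-1-s\geq(e^{s/2}-1)^2$, we get
\[
R_\Psi(u,v)=\Psi(v)\Big(e^s-1-s+\frac{|u-v|^2}2\Big)\geq\big(\sqrt{\Psi(u)}-\sqrt{\Psi(v)}\big)^2+\frac{\Psi(v)}2|u-v|^2.
\]
On the other hand, $0\leq\Psi\leq1$ and \eqref{Theta} imply
\begin{align*}
|F(u)-F(v)|&\leq|\Psi(u)-\Psi(v)|+\Psi(v)|\Theta(u)-\Theta(v)|\\
&\leq2\big|\sqrt{\Psi(u)}-\sqrt{\Psi(v)}\big|+C\sqrt{1+k}\sqrt{\Psi(v)}\,|u-v|.
\end{align*}
This proves \eqref{adm}.
Finally, \eqref{second} follows from \eqref{Theta}, the product rule, and the identities $\p\Psi(u)[w]=\Psi(u)\,u\cdot w$ and $\p^2\Psi(u)[w,w]=\Psi(u)((u\cdot w)^2+|w|^2)$.
\end{proof}

To incorporate the densities, we associate with an admissible pair the function
\begin{equation}\label{Phi}
\Phi(u,p):=|p|^2P(u),\qquad P(u):=1+\frac1{2-\Psi(u)},\qquad (u,p)\in\cC\times\C.
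\end{equation}
Note that $0\leq\Phi(u,p)\leq2|p|^2$.

\begin{lemma}\label{L:2}
Let $(F,\Psi)$ be $\Lambda$-admissible. For $(u,p),\,(v,q)\in\cC\times\C$ we have
\begin{equation}\label{RPhi}
R_\Phi((u,p),(v,q))\geq|p-q|^2+\frac{|q|^2}4R_\Psi(u,v)\geq\frac{|F(u)p-F(v)q|^2}{8\Lambda^2}.
\end{equation}
In particular, $\Phi$ is convex.
\end{lemma}
\begin{proof}
The function $(p,y)\mapsto|p|^2/y$ is convex on $\C\times(0,\infty)$.
With $y_0:=2-\Psi(v)\in[1,2]$ we thus have
\[
\frac{|p|^2}{2-\Psi(u)}\geq\frac{|q|^2}{y_0}+\frac{2q\cdot(p-q)}{y_0}+\frac{|q|^2}{y_0^2}\big(\p\Psi(v)[u-v]+R_\Psi(u,v)\big).
\]
Since the remainder of $|p|^2$ is $|p-q|^2$, the first inequality follows.
The second one is a consequence of \eqref{adm} and $|F(u)p-F(v)q|^2\leq2|p-q|^2+2|q|^2|F(u)-F(v)|^2$.
\end{proof}

\subsection{The regularity of the means}
In this subsection $(F,\Psi)$ is $\Lambda$-admissible and $a:\R\to\cC$ is measurable.
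If an interval $J$ is split into two intervals $I$ and $I'$, the linear terms in $|I|R_\Psi(a_I,a_J)+|I'|R_\Psi(a_{I'},a_J)$ cancel.
As $R_\Psi\geq0$, it follows that
\begin{equation}\label{split}
|I|R_\Psi(a_I,a_J)\leq|I|\Psi(a_I)+|I'|\Psi(a_{I'})-|J|\Psi(a_J).
\end{equation}
The same holds for $\Phi$ and functions with values in $\cC\times\C$.
We first use \eqref{split} on a single scale.

\begin{lemma}\label{L:3}
Given $y\in\R$ and $0<h\leq T$, it holds that
\[
\int_T^{2T}|F(a_{[y-t,y]})-F(a_{[y-t-h,y]})|^2\,\rd t\leq3\Lambda^2h.
\]
\end{lemma}
\begin{proof}
Let $g(t):=t\Psi(a_{[y-t,y]})\in[0,t]$.
By \eqref{adm} and \eqref{split}, the integrand is at most $\Lambda^2T^{-1}(g(t)+h-g(t+h))$.
It remains to note that
\[
\int_T^{2T}(g(t)+h-g(t+h))\,\rd t\leq Th+\int_T^{T+h}g(t)\,\rd t\leq3Th.\qedhere
\]
\end{proof}

The next estimate involves all scales.

\begin{prop}\label{P:1}
Given $\beta\in L_2(\R)$, set $U(t):=F(a_t)\beta_t$. Then
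\[
\int_0^\infty\int_\R|t\xi|^{1/2}|\widehat{U(t)}(\xi)|^2\,\rd\xi\,\frac{\rd t}t\leq C\Lambda^2\|\beta\|_2^2.
\]
\end{prop}
\begin{proof}
The function $E(t):=\int_\R\Phi(a_t,\beta_t)\,\rd x$ takes values in $[0,2\|\beta\|_2^2]$.
Fix $r>0$.
We apply \eqref{split} to $\Phi$ and $J=[x,x+(1+r)t]$, first with $I=[x,x+t]$ and then with $I=[x+rt,x+(1+r)t]$.
After integration in $x$, Lemma~\ref{L:2} shows that both
$\|U(t)-U((1+r)t)\|_2^2$ and $\|\tau_{rt}U(t)-U((1+r)t)\|_2^2$ are bounded by
\[
8\Lambda^2\Big(\big[E(t)-E((1+r)t)\big]+r\big[E(rt)-E((1+r)t)\big]\Big).
\]
For $\lambda>1$ and $0<\e<\varrho$ we have
\[
\int_\e^\varrho(E(t)-E(\lambda t))\frac{\rd t}t=\int_\e^{\lambda\e}E(t)\frac{\rd t}t-\int_\varrho^{\lambda\varrho}E(t)\frac{\rd t}t\leq2\|\beta\|_2^2\ln\lambda.
\]
Consequently,
\[
\int_0^\infty\|\tau_{rt}U(t)-U(t)\|_2^2\,\frac{\rd t}t\leq64\Lambda^2\big(\ln(1+r)+r\ln(1+1/r)\big)\|\beta\|_2^2.
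\]
The right side is integrable over $(0,\infty)$ with respect to $r^{-3/2}\,\rd r$.
Since $\int_0^\infty|e^{irs}-1|^2r^{-3/2}\,\rd r$ is a positive multiple of $|s|^{1/2}$, the claim follows from Plancherel's theorem.
\end{proof}

\section{The localization and the proof of the main results}\label{Sec:3}

Given $w=(a,\alpha,\beta)$, where $a:\R^d\to\cC$ is a Borel function and $\alpha,\beta\in L_2(\R^d)$, we set
\[
\cF(w):=\int_{\R^d}F(a)\alpha\beta\,\rd x.
\]
Averaging operators act on $w$ componentwise.
We compare the bilinear form of the commutator with the \emph{frozen form} $\int K(z)\cF(M_zw)\,\rd z$.

\subsection{The localization property}\label{Sec:3.1}

\begin{prop}\label{P:2}
Let $(F,\Psi)$ be $\Lambda$-admissible and let $K$ satisfy \eqref{K}. Then, for $0<\e<\varrho$,
\[
\Big|\int_{\e<|z|<\varrho}K(z)\Big(\int_{\R^d}F(M_za)(x)\alpha(x)\beta(x+z)\,\rd x-\cF(M_zw)\Big)\rd z\Big|\leq C\Lambda\|\alpha\|_2\|\beta\|_2.
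\]
\end{prop}
\begin{proof}
\noindent{\em Step 1.}
Changing $\e$ or $\varrho$ by a factor of at most $2$ changes the left side by at most $C\|\alpha\|_2\|\beta\|_2$.
We may thus assume that both are integer powers of $2$.
We write $z=t\omega$ and decompose $\R^d$ into lines parallel to $\omega$.
By the Cauchy--Schwarz inequality in $\omega^\perp$, it suffices to prove for functions on $\R$ that
\begin{equation}\label{1d}
\Big|\int_\e^\varrho\kappa(t)\int_\R F(a_t)\big(\alpha\,\tau_t\beta-\alpha_t\beta_t\big)\,\rd x\,\frac{\rd t}t\Big|\leq C\Lambda\|\alpha\|_2\|\beta\|_2,
\end{equation}
where $\kappa=\kappa_\omega$.
We split
\begin{equation}\label{three}
\alpha\,\tau_t\beta-\alpha_t\beta_t=(\alpha-\alpha_t)\beta_t+\alpha_t(\tau_t\beta-\beta_t)+(\alpha-\alpha_t)(\tau_t\beta-\beta_t).
\end{equation}
In view of \eqref{mu} we have
\[
\int_0^\infty\int_\R|t\xi|^{-1/2}|1-\mu(t\xi)|^2|\widehat\alpha(\xi)|^2\,\rd\xi\,\frac{\rd t}t\leq C\|\alpha\|_2^2.
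\]
Together with Proposition~\ref{P:1} and the Cauchy--Schwarz inequality, this shows that the first term in \eqref{three} contributes at most $C\Lambda\|\alpha\|_2\|\beta\|_2$ to \eqref{1d}.
The second term is treated in the same way, with $\alpha$ and $\beta$ interchanged.
It remains to estimate $\sum_{j}|J_j(\alpha,\beta)|$, where
\[
J_j(\alpha,\beta):=\int_{2^j}^{2^{j+1}}\kappa(t)\int_\R F(a_t)(\alpha-\alpha_t)(\tau_t\beta-\beta_t)\,\rd x\,\frac{\rd t}t,\qquad j\in\Z.
\]

\noindent{\em Step 2.}
Let $\Pi_l$, $l\in\Z$, be the Fourier projection onto $\{1\leq2^l|\xi|<2\}$, and let $\gamma:=\min\{\delta,1/4\}$.
We show that
\begin{equation}\label{Jj}
|J_j(\alpha,\beta)|\leq C\Lambda2^{-\gamma|j-l|}\|\alpha\|_2\|\beta\|_2\qquad\text{if $\alpha=\Pi_l\alpha$.}
\end{equation}
Set $T:=2^j$ and $h:=2^l$, and let $t\in[T,2T]$.
If $l\geq j$, then $\|\alpha-\alpha_t\|_2\leq C(T/h)\|\alpha\|_2$ by \eqref{mu}, and \eqref{Jj} follows.
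If $l<j$, we write
\[
(\alpha-\alpha_t)(\tau_t\beta-\beta_t)=\alpha\,\tau_t\beta-\alpha\beta_t-\alpha_t(\tau_t\beta-\beta_t).
\]
The last term is acceptable because $\|\alpha_t\|_2\leq C(h/T)\|\alpha\|_2$.
Since $|t\xi|\geq T/h$ on the support of $\widehat\alpha$, Proposition~\ref{P:1} bounds the contribution of $\alpha\beta_t$ by $C\Lambda(h/T)^{1/4}\|\alpha\|_2\|\beta\|_2$.
The first term contributes $\iint\cN(x,y)\alpha(x)\beta(y)\,\rd x\,\rd y$, where
\[
\cN(x,y):=F(a_{[x,y]})\frac{\kappa(y-x)}{y-x}{\bf 1}_{[T,2T]}(y-x).
\]
As $|1-e^{ih\xi}|\geq1/2$ on the support of $\widehat\alpha$, we have $\alpha=\phi-\tau_h\phi$ with $\|\phi\|_2\leq2\|\alpha\|_2$.
The double integral therefore equals
\[
\iint\big(\cN(x,y)-\cN(x-h,y)\big)\phi(x)\beta(y)\,\rd x\,\rd y.
\]
The new kernel vanishes unless $0\leq y-x\leq2T$, and for each $y$ we have
\[
\int_\R|\cN(x,y)-\cN(x-h,y)|^2\,\rd x\leq\frac CT\Big(\frac hT+\Lambda^2\frac hT+\Big(\frac hT\Big)^{2\delta}\Big).
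\]
Here the three terms come from the two jumps of the cutoff, from Lemma~\ref{L:3}, and from \eqref{K}, respectively.
By the Cauchy--Schwarz inequality, first in $x\in[y-2T,y]$ and then in $y$, the double integral is at most $C\Lambda(h/T)^\gamma\|\phi\|_2\|\beta\|_2$.
This proves \eqref{Jj}.\medskip

\noindent{\em Step 3.}
The reflection $x\mapsto-x$ interchanges the roles of $\alpha$ and $\beta$ in $J_j$.
Hence \eqref{Jj} also holds if $\beta=\Pi_l\beta$ and $\alpha$ is arbitrary.
Taking the geometric mean of the two estimates, we obtain
\[
|J_j(\Pi_l\alpha,\Pi_m\beta)|\leq C\Lambda2^{-\gamma|j-l|/2}2^{-\gamma|j-m|/2}\|\Pi_l\alpha\|_2\|\Pi_m\beta\|_2.
\]
Young's inequality in $\ell_2(\Z)$ now gives $\sum_j|J_j(\alpha,\beta)|\leq C\Lambda\|\alpha\|_2\|\beta\|_2$, which completes the proof.
\end{proof}

Since $M_{-z}w=(M_zw)(\cdot-z)$, we have $\cF(M_{-z}w)=\cF(M_zw)$.
The frozen form thus vanishes for odd kernels, and Proposition~\ref{P:2} yields
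\begin{equation}\label{odd}
\Big\|\int_{\e<|z|<\varrho}K(z)F(M_za)\,\beta(\cdot+z)\,\rd z\Big\|_2\leq C\Lambda\|\beta\|_2\qquad\text{if $K$ is odd.}
\end{equation}

\subsection{The frozen form}\label{Sec:3.2}
This subsection is needed only for Theorem~\ref{MT2}~(i), and here $(F,\Psi)$ is the pair \eqref{ex}.
We set
\[
\cE(w):=\int_{\R^d}\big(\Phi(a,\alpha)+\Phi(a,\beta)\big)\,\rd x,
\]
and we write $A_\nu\phi(x):=\int\phi(x+y)\,\rd\nu(y)$ for a Borel probability measure $\nu$ on $\R^d$.

\begin{lemma}\label{L:4}
\begin{itemize}
\item[(i)] For all $w$ and $\nu$ we have
\[
|\cF(w)-\cF(A_\nu w)|\leq C(1+k)\big(\cE(w)-\cE(A_\nu w)\big).
\]
\item[(ii)] Given a Borel function $b:\R^d\to\cC$ and $\phi,\phi_0\in L_2(\R^d)$, we have
\begin{multline*}
\int_{\R^d}\big(\Phi(b,\phi)-\Phi(A_\nu b,A_\nu\phi)\big)\,\rd x\\
\leq C\iint\big(|\phi(x+y)-\phi_0(x)|^2+n|\phi_0(x)|^2|b(x+y)-b(x)|^2\big)\,\rd\nu(y)\,\rd x.
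\end{multline*}
\end{itemize}
\end{lemma}
\begin{proof}
By \eqref{RPhi}, the Hessian of $\Phi$ at $(u,p)$ in the direction $(\dot u,\dot p)$ is at least $2|\dot p|^2+|p|^2\p^2\Psi(u)[\dot u,\dot u]/4$.
By \eqref{second}, the Hessian of $F(u)pq$ in the direction $(\dot u,\dot p,\dot q)$ is bounded in modulus by
\[
C(1+k)\big((|p|^2+|q|^2)\p^2\Psi(u)[\dot u,\dot u]+|\dot p|^2+|\dot q|^2\big).
\]
Hence, for $C$ large enough and all $\sigma\in\R$, the function
\[
C(1+k)\big(\Phi(u,p)+\Phi(u,q)\big)-\re\big(e^{i\sigma}F(u)pq\big)
\]
is convex.
By Jensen's inequality its integral does not increase when $w$ is replaced by $A_\nu w$, which proves (i).

For (ii), fix $x$ and let $\langle\cdot\rangle$ denote the $\nu$-mean in $y$.
We abbreviate $b=b(x+y)$, $\phi_0=\phi_0(x)$, and $\eta:=\phi(x+y)-\phi_0$.
Expanding $|\phi_0+\eta|^2$ gives
\[
\langle\Phi(b,\phi)\rangle-\Phi(\langle b\rangle,\langle\phi\rangle)\leq|\phi_0|^2\big\langle R_P(b,\langle b\rangle)\big\rangle+2\phi_0\cdot\big\langle\eta\,(P(b)-P(\langle b\rangle))\big\rangle+2\langle|\eta|^2\rangle.
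\]
Since $|\p P|^2+|\p^2P|\leq Cn$ on $\cC$, the right side is at most $C\langle|\eta|^2\rangle+Cn|\phi_0|^2\langle|b-\langle b\rangle|^2\rangle$.
The variance only increases if $\langle b\rangle$ is replaced by $b(x)$, and integration in $x$ yields (ii).
\end{proof}

Let $\nu_j$ be the normalized Lebesgue measure on $[-2^j,2^j]^d$, and set $A_j:=A_{\nu_j}$.
We use the Carleson embedding theorem in the following form, see \cite[Chapter~II, \S2]{St93}.
If $V_j\geq0$ are measurable functions such that $\sum_{2^j\leq\ell(Q)}\int_QV_j\,\rd x\leq C_0|Q|$ for every cube $Q$, with $\ell(Q)$ denoting its side length, then
\begin{equation}\label{Carl}
\sum_{j\in\Z}\int_{\R^d}|A_j\phi|^2V_j\,\rd x\leq CC_0\|\phi\|_2^2,\qquad\phi\in L_2(\R^d).
\end{equation}

\begin{prop}\label{P:3}
Let $K$ satisfy \eqref{K} and let $0<\e<\varrho$. Then
\[
\Big|\int_{\e<|z|<\varrho}K(z)\cF(M_zw)\,\rd z\Big|\leq C(1+k)\ln(2+n)\|\alpha\|_2\|\beta\|_2.
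\]
\end{prop}
\begin{proof}
We may assume that $\|\alpha\|_2=\|\beta\|_2=1$ and that $\e,\varrho$ are integer powers of $2$.
Let $L\geq1$ be the smallest integer with $2^L\geq n^2$, and set $Z_j:=\{2^j\leq|z|<2^{j+1}\}$.\medskip

\noindent{\em Step 1.}
We have $A_{j+1}=A_\nu A_j$, where $\nu$ is the uniform distribution on $\{\pm2^j\}^d$.
The numbers $\cE_j:=\cE(A_jw)\in[0,4]$ are therefore nonincreasing.
By Lemma~\ref{L:4}~(i), the sequence $(\cF(A_jw))_j$, which is bounded by $1$, has total variation at most $C(1+k)$.
Summation by parts and the last condition in \eqref{K} give
\begin{equation}\label{Abel}
\Big|\sum_{\e\leq2^j<\varrho}\cF(A_{j-L}w)\int_{Z_j}K(z)\,\rd z\Big|\leq C(1+k).
\end{equation}
For $z\in Z_j$ we define the nonnegative quantities
\[
X_z:=\cE(M_zw)-\cE(A_{j-L}M_zw),\qquad Y_z:=\cE_{j+L}-\cE(M_zA_{j+L}w).
\]
All averaging operators commute, so that $\cE(M_zA_{j-L}w)\geq\cE(M_zA_{j+L}w)$.
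Comparing both $M_zw$ and $A_{j-L}w$ with $M_zA_{j-L}w$, we infer from Lemma~\ref{L:4}~(i) that
\[
|\cF(M_zw)-\cF(A_{j-L}w)|\leq C(1+k)\big(X_z+Y_z+\cE_{j-L}-\cE_{j+L}\big).
\]
Moreover, $\sum_j(\cE_{j-L}-\cE_{j+L})\leq8L\leq C\ln(2+n)$.
In view of \eqref{Abel} it thus suffices to prove that
\begin{equation}\label{XY}
\int_{\R^d}(X_z+Y_z)\frac{\rd z}{|z|^d}\leq C.
\end{equation}

\noindent{\em Step 2.}
For scalar or vector-valued functions $\phi$ we set
\begin{align*}
D_j[\phi](x)&:=\int_{Z_j}\int|M_z\phi(x+y)-A_j\phi(x)|^2\,\rd\nu_{j-L}(y)\frac{\rd z}{|z|^d},\\
V_j[\phi](x)&:=\int_{Z_j}\int|M_z\phi(x+y)-M_z\phi(x)|^2\,\rd\nu_{j-L}(y)\frac{\rd z}{|z|^d},\\
W_j[\phi](x)&:=\int_{Z_j}\int_0^1|A_{j+L}\phi(x+sz)-A_{j+L}\phi(x)|^2\,\rd s\frac{\rd z}{|z|^d}.
\end{align*}
Let $\lambda:=2^j|\xi|$.
The symbol of $A_j$ is bounded by $C\min\{1,\lambda^{-1}\}$ and differs from $1$ by at most $C\lambda$.
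The symbol of $M_z$ is $\mu(z\cdot\xi)$, and integrating \eqref{mu} over spheres gives
\[
\int_{Z_j}|\mu(z\cdot\xi)|^2\frac{\rd z}{|z|^d}\leq C\min\{1,\lambda^{-1}\}.
\]
By Plancherel's theorem, the integrals of $D_j[\phi]$, $V_j[\phi]$, and $W_j[\phi]$ over $\R^d$ are bounded by $C$ times the integrals of $|\widehat\phi|^2$ against
\[
\min\{\lambda^2,\lambda^{-1}\},\qquad \min\{1,4^{-L}\lambda^2\}\min\{1,\lambda^{-1}\},\qquad \min\{1,\lambda^2\}\min\{1,4^{-L}\lambda^{-2}\},
\]
respectively. Summing over $j$, we arrive at
\begin{equation}\label{DVW}
\sum_j\int_{\R^d}D_j[\phi]\,\rd x\leq C\|\phi\|_2^2,\qquad \sum_j\int_{\R^d}\big(V_j[\phi]+W_j[\phi]\big)\,\rd x\leq C2^{-L}\|\phi\|_2^2.
\end{equation}

\noindent{\em Step 3.}
We apply Lemma~\ref{L:4}~(ii) to $X_z$ with $\phi_0=A_j\alpha$ and $\phi_0=A_j\beta$, and to $Y_z$ with $\phi_0=A_{j+L}\alpha$ and $\phi_0=A_{j+L}\beta$.
This bounds the left side of \eqref{XY} by
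\[
C\sum_{\phi\in\{\alpha,\beta\}}\sum_j\int_{\R^d}\big(D_j[\phi]+W_j[\phi]+n|A_j\phi|^2V_j[a]+n|A_{j+L}\phi|^2W_j[a]\big)\,\rd x.
\]
The first two terms are controlled by \eqref{DVW}.
If $2^j\leq\ell(Q)$, then on the cube $Q$ the functions $V_j[a]$ and $W_{j-L}[a]$ depend only on the restriction of $a$ to a fixed dilate $Q^*$ of $Q$.
Since $|a|^2\leq n$, the estimate \eqref{DVW} for $a{\bf 1}_{Q^*}$ shows that $(V_j[a])_j$ and $(W_{j-L}[a])_j$ satisfy the hypothesis of \eqref{Carl} with $C_0=Cn2^{-L}$.
The last two terms thus contribute at most $Cn^22^{-L}\leq C$, and \eqref{XY} follows.
\end{proof}

\subsection{The proof of the main results}\label{Sec:3.3}

\begin{proof}[Proof of Theorem~\ref{MT2}]
The function $a:=(a_1,\ldots,a_n)$ takes values in the set $\cC$ from \eqref{ex}, and $\prod_iM_za_i=F(M_za)$.
Assertion (ii) is therefore a consequence of Lemma~\ref{L:1} and \eqref{odd}.
Assertion (i) follows by duality from Lemma~\ref{L:1} and Propositions~\ref{P:2} and~\ref{P:3}.
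For $k\geq3$, the last assertion is provided by Lemma~\ref{L:A2}, with $a_1=\ldots=a_k=a$ and $a_i=1$ for $i>k$.
For $k\leq2$ it suffices to take all $a_i=1$ and a fixed nonzero, compactly supported kernel.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MT1}]
By homogeneity we may assume that $a_i:=b_i'$ satisfies $|a_i|\leq1$.
The kernel $K(z):=-1/z$ is odd and satisfies \eqref{K} with $d=\delta=1$, and the operators $\pi^{-1}T_{\e,\varrho}$ are the truncations of \eqref{Bn}.
As is well known, the principal value in \eqref{Bn} exists almost everywhere, see \cite{CM78,CMM82}.
The upper bound now follows from Theorem~\ref{MT2}~(ii) and Fatou's lemma.

Choosing $b_i={\rm id}_\R$ for all $i$ gives the Hilbert transform, so that $c_{n,k}\geq1$.
Let now $k\geq1$ and let $a$ be the function from Lemma~\ref{L:A1}.
We take $b_1=\ldots=b_k$ to be a primitive of $a$, $b_i={\rm id}_\R$ for $i>k$, and $\alpha:={\bf 1}_{[-2\ell,2\ell]}$.
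For $|x|\leq\ell$, the region $|x-y|<\ell$ contributes $\cT[a](x)+o(1)$ to the integral in \eqref{Bn}, uniformly as $\ell\to\infty$, where $\cT$ is defined in \eqref{cT}.
The remaining region contributes at most $2\ln3$.
Letting $\ell\to\infty$, we obtain
\[
\sqrt2\,\pi\,c_{n,k}\geq\|\cT[a]\|_*-2\ln3\geq C^{-1}\sqrt k-2\ln3.
\]
Together with $c_{n,k}\geq1$, this proves the lower bound.
\end{proof}

\begin{rem}
The estimate \eqref{odd} applies to other nonlinearities as well.
Let $\cC=[-M,M]$ and $\Psi(u):=(1+u^2)^{1/2}(1+M^2)^{-1/2}$. A direct computation gives
\[
(1+M^2)^{1/2}R_\Psi(u,v)\geq1-\cos(\arctan u-\arctan v).
\]
For $F(u):=(1+iu)^{-1}$ we have $|F(u)-F(v)|=|\sin(\arctan u-\arctan v)|$.
Hence $(F,\Psi)$ is $\Lambda$-admissible with $\Lambda^2=2(1+M^2)^{1/2}$.
Thus \eqref{odd} recovers Murai's sharp bound $C(1+M)^{1/2}$ for the operator with kernel $(x-y+i(f(x)-f(y)))^{-1}$, where $f$ is real and $\|f'\|_\infty\leq M$.
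\end{rem}

\appendix
\section{Some examples with large commutators}\label{App}

We begin with the example used in Theorem~\ref{MT1}.
Fix $k\geq1$.
For a smooth $2\pi$-periodic function $a$ with $|a|\leq1$ we set
\begin{equation}\label{cT}
\cT[a](x):=\int_0^\infty\frac{a_t(x-t)^k-a_t(x)^k}t\,\rd t.
\end{equation}
Every smooth $2\pi$-periodic function $\phi$ satisfies
\begin{equation}\label{per}
|\phi_t(x-t)-\phi_t(x)|\leq C\min\{t\|\phi'\|_\infty,\ t^{-1}\|\phi-\langle\phi\rangle\|_\infty\}\leq C\|\phi'\|_\infty\min\{t,t^{-1}\},
\end{equation}
where $\langle\cdot\rangle$ now denotes the mean over a period.
Hence \eqref{cT} converges absolutely and uniformly, and $\cT[a]$ is continuous and periodic with $\langle\cT[a]\rangle=0$.
We write $\|\phi\|_*^2:=\langle|\phi|^2\rangle$.

\begin{lemma}\label{L:A1}
There exists a smooth $2\pi$-periodic function $a$ with $|a|=1$ and $\|\cT[a]\|_*\geq C^{-1}\sqrt k$, where $C$ is an absolute constant.
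\end{lemma}
\begin{proof}
\noindent{\em Step 1.}
Let $\eta(x):=\exp(i\e k^{-1}\cos x)$ with $\e\in(0,1]$.
The means $p:=\eta_t(x-t)$ and $q:=\eta_t(x)$ lie in the closed unit disc, within distance $\e/k$ of $1$.
Therefore $|p^k-q^k-k(p-q)|\leq\e k|p-q|$.
Moreover, $|k\eta'|\leq\e$ and $|(k\eta-i\e\cos)'|\leq\e^2$.
Using \eqref{per}, we get
\[
\Big|p^k-q^k-2i\e\sin x\,\frac{1-\cos t}t\Big|\leq C\e^2\min\{t,t^{-1}\},
\]
and integration yields $|\cT[\eta](x)-i\pi\e\sin x|\leq C\e^2$.
We fix $\e$, independently of $k$, so small that $\|\cT[\eta]\|_*\geq\e$.
We also note that $\re\langle\eta\rangle\geq1-1/(2k^2)$, which implies $|\langle\eta\rangle|^{2k}\geq1-1/k$.\medskip

\noindent{\em Step 2.}
Let $a$ be smooth and $2\pi$-periodic with $|a|=1$, and set $a^N(x):=a(x)\eta(Nx)$ for $N\in\N$.
We claim that, uniformly in $x$,
\begin{equation}\label{two}
\cT[a^N](x)=a(x)^k\,\cT[\eta](Nx)+\langle\eta\rangle^k\,\cT[a](x)+o(1)\qquad\text{as $N\to\infty$.}
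\end{equation}
In this step the constants may depend on $a$ and $k$.
Let $\rho:=N^{1/3}$ and $x'\in\{x,x-t\}$.
For $t\leq\rho/N$ we have $a^N_t(x')=a(x)\eta_{Nt}(Nx')+O(t)$.
This range thus contributes $a(x)^k\cT[\eta](Nx)+O(\rho/N+1/\rho)$ to $\cT[a^N](x)$.
For $\rho/N\leq t\leq\rho$, integration by parts gives
\[
a^N_t(x')=\langle\eta\rangle a_t(x')+O\big((Nt)^{-1}+N^{-1}\big).
\]
This range contributes $\langle\eta\rangle^k\cT[a](x)+O(1/\rho+N^{-1}\ln N+\rho/N)$.
Finally, the range $t\geq\rho$ contributes $O(1/\rho)$, by the first inequality in \eqref{per}.
This proves \eqref{two}.\medskip

\noindent{\em Step 3.}
Since $\langle\cT[\eta]\rangle=0$, the functions $\cT[\eta](N\,\cdot)$ converge weakly to zero.
From \eqref{two} and $|a|=1$ we infer that
\[
\lim_{N\to\infty}\|\cT[a^N]\|_*^2=\|\cT[\eta]\|_*^2+|\langle\eta\rangle|^{2k}\|\cT[a]\|_*^2\geq\e^2+(1-1/k)\|\cT[a]\|_*^2.
\]
The function $a^N$ is again smooth, $2\pi$-periodic, and of modulus one.
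Hence the supremum $S$ of $\|\cT[a]\|_*^2$ over all such functions is either infinite or satisfies $S\geq\e^2+(1-1/k)S$.
In both cases $S\geq k\e^2$.
\end{proof}

The second example shows that the growth is faster for even kernels.

\begin{lemma}\label{L:A2}
Given $k\geq3$, there exist a Borel function $a:\R^d\to\C$ with $|a|=1$ and a radial kernel $K$, which satisfies \eqref{K} and has compact support in $\R^d\setminus\{0\}$, such that
\[
T[\alpha]:=\int_{\R^d}K(z)(M_za)^k\alpha(\cdot+z)\,\rd z
\]
satisfies $\|T\|_{\kL(L_2(\R^d))}\geq C^{-1}k$.
\end{lemma}
\begin{proof}
Let $r$ be the $1$-periodic function which equals $1$ on $[0,1/2)$ and $-1$ on $[1/2,1)$.
Fix a nonzero function $0\leq\chi\in{\rm C}_0^\infty((1,2))$.
For even $N\geq4$ we set
\[
a(x):=\prod_{l=1}^k\exp\Big(\frac{i\pi}kr(N^lx_1)\Big),\qquad K(z):=\frac{c}{|z|^d}\sum_{j=1}^k(-1)^j\chi(N^{j+1/2}|z|).
\]
The terms of the sum have disjoint supports and alternating signs.
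Thus \eqref{K} holds for some $c>0$ which is independent of $k$ and $N$.

Let $z=N^{-j-1/2}\zeta$, where $1\leq|\zeta|\leq2$ and $\zeta_1\neq0$.
For all $x\in[0,1]^d$ outside a set of measure $O(N^{-1/2})$, the factors of $a$ with $l\leq j$ are constant on the segment $[x,x+z]$, and the $k$th power of their product is $(-1)^j$.
The product of the other factors is $N^{-j-1}$-periodic in $x_1$.
As $N$ is even, its mean over a period is $\cos(\pi/k)^{k-j}$, and its mean over the segment differs from this value by $O(N^{-1/2}/|\zeta_1|)$.
For $\alpha:={\bf 1}_{[-1,2]^d}$, dominated convergence therefore gives
\[
\lim_{N\to\infty}\int_{[0,1]^d}T[\alpha]\,\rd x=c\int_{\R^d}\frac{\chi(|\zeta|)}{|\zeta|^d}\,\rd\zeta\ \sum_{j=1}^k\cos(\pi/k)^{k(k-j)}.
\]
Since $\inf_{k\geq3}\cos(\pi/k)^{k^2}>0$, the claim follows by choosing $N$ large.
\end{proof}

\end{document}
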